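\documentclass{amsart}
\usepackage{amssymb,booktabs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{theorem}{section}
\numberwithin{table}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ft}{\widehat}
\newcommand{\LP}{\mathrm{LP}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[The optimal linear programming bound for binary codes]
{The optimal linear programming bound for binary codes via sign uncertainty}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponential growth rate of Delsarte's linear programming
bound for binary codes at every relative distance. The answer is an
alternating series of binary entropies, parametrized by complete elliptic
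integrals. To our knowledge it was previously known only at rate $1/2$.
As in the work of Cohn and Gon\c{c}alves, the linear program is related to an
uncertainty principle for the signs of a function and its Fourier transform.
One explicit subharmonic function proves both bounds: it majorizes the
weight enumerator of every competitor, and its Riesz measure supplies the roots
of asymptotically optimal ones. We also find the sharp asymptotic tradeoff in
both sign uncertainty principles on the Hamming cube.
\end{abstract}

\maketitle

\section{Introduction}

A linear programming bound limits the size of a code by means of an auxiliary
function whose values and Fourier coefficients have prescribed signs. For
binary codes the method is due to Delsarte \cite{D}, and McEliece, Rodemich,
Rumsey, and Welch \cite{MRRW} used it in 1977 to prove asymptotic bounds that
stood for almost fifty years. How much the method can prove has been a basic
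question ever since. It can be stated precisely as follows.

Write $|x|$ for the Hamming weight of $x\in\{0,1\}^n$, and normalize the Fourier
transform of $f\colon\{0,1\}^n\to\R$ by
\[
\ft f(\xi)=\sum_x f(x)(-1)^{\langle x,\xi\rangle}.
\]
Call $f$ \emph{admissible for distance $d$} if
\begin{enumerate}
\item $f(x)\le0$ whenever $|x|\ge d$, and
\item $\ft f\ge0$ everywhere and $\ft f(0)>0$.
\end{enumerate}
Let $\LP(n,d)$ be the minimum of $2^nf(0)/\ft f(0)$ over all such $f$. Delsarte
proved that a code of length $n$ and minimum distance at least $d$ has at most
$\LP(n,d)$ words. By averaging over permutations of the coordinates, we may take
$f$ to be \emph{radial}, i.e., a function of $|x|$.

\begin{problem}[Asymptotic Delsarte problem]\label{problem}
For $0<\delta<1/2$, determine the limit of $n^{-1}\log_2\LP(n,\delta n)$ as
$n\to\infty$.
\end{problem}

Barg and Jaffe \cite{BJ} studied this problem numerically. Samorodnitsky
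\cite{Sam} and Navon and Samorodnitsky \cite{NS} proved lower bounds, which
show that the program cannot reach the Gilbert--Varshamov bound. In 2026,
OpenAI \cite{O} determined the exponent of the analogous Cohn--Elkies program
\cite{CE} for sphere packing, as conjectured in \cite{ACHLT}, and improved on
the bounds of \cite{MRRW}. Further bounds for codes appeared in \cite{AG,GJL}.
Salmon \cite{Sal} then solved Problem~\ref{problem} at one point: the limit is
$1/2$ when $\delta=1/2-1/\pi$. We know of no other $\delta$ for which the answer
had been found.

Our main result solves the problem for every $\delta$. For $0<k<1$, let $K$ and
$E$ be the complete elliptic integrals of modulus $k$, let $k'=\sqrt{1-k^2}$ and
$K'=K(k')$, and let $q=e^{-\pi K'/K}$ be the nome. With $H$ the binary entropy
function in bits, set
\[
S(k)=\sum_{j\ge1}(-1)^{j-1}H\Big(\frac{q^j}{1+q^j}\Big).
\]
Define $R$ by $R(1/2-1/\pi)=1/2$ and
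\begin{equation}\label{eq:R}
R\Big(\frac12-\frac{E}{\pi}\Big)=1-S(k),\qquad
R\Big(\frac12-\frac{E-k'^2K}{\pi k}\Big)=S(k).
\end{equation}
As $k$ varies, the first formula covers $0<\delta<1/2-1/\pi$ and the second
covers $1/2-1/\pi<\delta<1/2$. The function $R$ is continuous and strictly
decreasing (Lemma~\ref{lem:series}).

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1/2)$,
\[
\lim_{n\to\infty}\frac1n\log_2\LP(n,\delta n)=R(\delta).
\]
In particular, binary codes of relative distance $\delta$ have asymptotic rate
at most $R(\delta)$, and no choice of auxiliary functions in Delsarte's program
proves a smaller bound.
\end{theorem}

See Table~\ref{table} for numerical values. The theorem does not determine the
true rate of binary codes, which may be smaller than $R(\delta)$.

Our setting has a Euclidean parallel in the work of Cohn and Gon\c{c}alves
\cite{CG}. They showed that the Cohn--Elkies bound is governed by a companion
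to the uncertainty principle of Bourgain, Clozel, and Kahane \cite{BCK}, in
which $f$ and $\ft f$ have opposite signs far from the origin. The mechanism is
that the sign conditions force half of the $L^1$ mass of $f$ into a ball, and
the Fourier transform obstructs such concentration. In $\R^d$, a dilation
makes the radii for $f$ and $\ft f$ equal and reduces everything to
eigenfunctions. The cube has no dilations, so eigenfunctions see only rate
$1/2$. To reach the other rates we keep the two radii separate, and the
uncertainty constant becomes a curve.

\begin{theorem}\label{thm:sign}
Let $s\in\{\pm1\}$ and $\alpha,\beta\in(0,1/2)$. Consider nonzero radial
functions $f\colon\{0,1\}^n\to\R$ such that
\begin{enumerate}
\item $f(x)\ge0$ for $|x|\ge\alpha n$, while $\ft f(0)\le0$, and
\item $s\ft f(\xi)\ge0$ for $|\xi|\ge\beta n$, while $sf(0)\le0$.
\end{enumerate}
If $R(\alpha)+R(\beta)<1$, then such a function exists for all large $n$. If
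$R(\alpha)+R(\beta)>1$, then none exists for large $n$.
\end{theorem}

Sign uncertainty on the cube was introduced by Gon\c{c}alves, Oliveira e Silva,
and Ramos \cite{GOR}, and the eigenfunction case, with threshold
$\alpha=\beta=1/2-1/\pi$, is treated in \cite{Sal}.

Our lower bounds extend the mass concentration arguments of \cite{O} and of
Salmon's half-disk principle \cite{Sal}. Away from rate $1/2$ the relevant
domain has a free boundary, which we find explicitly. Our upper bounds come
from high powers of a polynomial that has positive coefficients both before and
after the MacWilliams transform. To produce it, we prove a two-sided version of
an approximation theorem of Bergweiler and Eremenko \cite{BE}.

Section~\ref{sec:potential} constructs the subharmonic function on which both
bounds rest. We prove Theorem~\ref{thm:main} in Section~\ref{sec:lp} and
Theorem~\ref{thm:sign} in Section~\ref{sec:sign}, and Section~\ref{sec:numerics}
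compares $R$ with the classical bounds.

\section{An extremal potential}\label{sec:potential}

We begin with a parametrization that covers both branches of \eqref{eq:R}. For
all $k>0$, let
\[
\delta_k=\frac12-\frac1\pi\int_0^{\pi/2}
\sqrt{\max(0,\,1-k^2\sin^2\theta)}\,d\theta.
\]
Then $\delta_k$ increases from $0$ to $1/2$, and
$\delta_k=\int_0^k\omega(\kappa)\,d\kappa$, where
\begin{equation}\label{eq:omega}
\omega(\kappa)=\frac1{\pi\kappa}\int_0^{\min(1,\kappa)}
\frac{v^2\,dv}{\sqrt{(1-v^2)(\kappa^2-v^2)}}\qquad(\kappa\ne1).
\end{equation}
Rescaling $v$ shows that $\omega(1/\kappa)=\kappa\,\omega(\kappa)$. Set
\[
I(\kappa)=\int_0^\infty\frac{d\zeta}{\sqrt{(1+\zeta^2)(1+\kappa^2\zeta^2)}},
\qquad
R_k=1-\frac1{\ln2}\int_0^k\omega(\kappa)I(\kappa)\,d\kappa.
\]
The last integral converges because $\omega$ is bounded and
$I(\kappa)=O(\ln(1/\kappa))$ near $0$.

Let $\Omega=\{y\in\C:|y|<1,\ \Re y>0\}$. The function
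\[
\sigma=\sigma(y)=\frac{1-y^2}{2y}
\]
maps $\Omega$ conformally onto the right half-plane, with $\sigma(1)=0$ and
$\sigma(0)=\infty$. The rest of $\partial\Omega$ goes to the imaginary axis.
Square roots will always be principal.

\begin{lemma}\label{lem:identity}
For $y\in\Omega$,
\[
\int_0^\infty\frac{\omega(\kappa)\,d\kappa}{\sqrt{1+\kappa^2\sigma^2}}
=\frac{y}{1+y}.
\]
\end{lemma}

\begin{proof}
By analytic continuation we can assume $\sigma>0$. Substituting
$\kappa=v/\cos\theta$ gives
\[
\int_v^\infty\frac{v\,d\kappa}{\kappa\sqrt{\kappa^2-v^2}\sqrt{1+\kappa^2\sigma^2}}
=\arctan\frac1{v\sigma}.
\]
By \eqref{eq:omega} and integration by parts, the integral in the lemma equals
\[
\frac1\pi\int_0^1\frac{v}{\sqrt{1-v^2}}\arctan\frac1{v\sigma}\,dv
=\frac12-\frac\sigma\pi\int_0^1\frac{\sqrt{1-v^2}}{1+\sigma^2v^2}\,dv
=\frac12-\frac{\sqrt{1+\sigma^2}-1}{2\sigma}.
\]
Since $\sqrt{1+\sigma^2}=(1+y^2)/(2y)$, this is $y/(1+y)$.
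\end{proof}

For $y\in\Omega$, define
\begin{equation}\label{eq:X}
X_k(y)=\int_0^k\frac{\omega(\kappa)\,d\kappa}{\sqrt{1+\kappa^2\sigma^2}}
=\frac y{1+y}-\int_k^\infty\frac{\omega(\kappa)\,d\kappa}{\sqrt{1+\kappa^2\sigma^2}}
\end{equation}
and $u_k(y)=\Re\int_1^yX_k(z)\,dz/z$. Because
$dy/y=-d\sigma/\sqrt{1+\sigma^2}$,
\[
u_k(y)=-\int_0^k\omega(\kappa)\,
\Re\bigg(\int_0^\sigma\frac{d\zeta}{\sqrt{1+\zeta^2}\sqrt{1+\kappa^2\zeta^2}}\bigg)d\kappa.
\]
For $\kappa\neq1$, the inner integral is a Schwarz--Christoffel map onto a
rectangle. Its real part is continuous on the closed half-plane including
$\infty$, and lies between $0$ and $I(\kappa)$. By dominated convergence, $u_k$
is continuous on $\overline\Omega$, with
\[
u_k(1)=0\qquad\text{and}\qquad u_k(0)=(R_k-1)\ln2.
\]
Extend $u_k$ continuously to $\C$ by the rules
\begin{equation}\label{eq:reflect}
u_k(-\bar y)=u_k(y),\qquad u_k(1/\bar y)=u_k(y)-\ln|y|.
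\end{equation}
We also have $u_k(\bar y)=u_k(y)$.

\begin{proposition}\label{prop:potential}
For each $k>0$, the following hold.
\begin{enumerate}
\item The function $u_k$ is subharmonic on $\C$, and it is harmonic outside the
union of
\[
A_k=\{|y|=1,\ |\sigma|\le1/k\}\quad\text{and}\quad
B_k=\{\Re y=0,\ |\sigma|\ge1/k\}.
\]
It equals $0$ on $A_k$ and $\ln\big(2^{R_k-1}|1+y|\big)$ on $B_k$.
\item For each $r>0$, $u_k(re^{i\theta})$ is nonincreasing in
$\theta\in[0,\pi/2]$. In particular, $u_k(y)\le u_k(|y|)$.
\item We have $R_k+R_{1/k}=1$ and
\[
\ln|1+t|+u_k\Big(\frac{1-t}{1+t}\Big)=u_{1/k}(t)+R_k\ln2.
\]
\item The restriction of $u_k$ to $[0,1]$ is $C^1$, with one-sided derivatives
$u_k'(1)=\delta_k$ and $u_k'(0)=1-2\delta_{1/k}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In polar coordinates on $\Omega$, we have $r\partial_ru_k=\Re X_k$ and
$\partial_\theta u_k=-\Im X_k$. If $y\in\Omega$ and $\Im y>0$, then $\Im\sigma<0$,
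so $(1+\kappa^2\sigma^2)^{-1/2}$ has positive real and imaginary parts. Hence
\eqref{eq:X} gives
\begin{equation}\label{eq:signs}
\Im X_k\ge0\qquad\text{and}\qquad\Re X_k\le\Re\frac{y}{1+y}
\end{equation}
for such $y$. The first inequality and the symmetries prove (2).

For (1), consider a point $y\ne0$ of $\partial\Omega$ with $\Im y\ge0$. If
$|\sigma|<1/k$, then the first integral in \eqref{eq:X} continues
holomorphically past this point and is real there. If $|\sigma|>1/k$, then the
second integral continues holomorphically and is purely imaginary there. Thus,
equality holds in the first part of \eqref{eq:signs} when $|\sigma|<1/k$, and in
the second part when $|\sigma|>1/k$. Note that $\Re(y/(1+y))$ equals $1/2$ on the
unit circle and $r^2/(1+r^2)$ at $y=ir$.

Along the unit circle, $\partial_\theta u_k=0$ while $|\sigma|<1/k$, so $u_k=0$
on $A_k$. By \eqref{eq:reflect}, the jump in $\partial_ru_k$ across the circle is
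$1-2\Re X_k$, which is nonnegative and vanishes where $|\sigma|>1/k$.

Along the segment from $0$ to $i$, we have $r\partial_ru_k=r^2/(1+r^2)$ while
$|\sigma|>1/k$. Integrating from $0$ and using the symmetries gives the stated
values on $B_k$. The jump in the normal derivative across this segment is
$2\Im X_k/r$, which is nonnegative and vanishes where $|\sigma|<1/k$.

Green's formula and the symmetries now prove (1) away from finitely many points
of $A_k\cup B_k$. These points are removable for subharmonicity, since $u_k$ is
continuous.

For (3), the involution $y=(1-t)/(1+t)$ preserves $\Omega$, and
$\sigma(y)=1/\sigma(t)$. On $\Omega$, the left side of (3) is the real part of a
holomorphic function whose image under $t\,d/dt$ is
\[
\frac t{1+t}-\sigma(y)X_k(y)=\sigma(y)\Big(\frac y{1+y}-X_k(y)\Big)
=\int_k^\infty\frac{\omega(\kappa)\,d\kappa}{\kappa\sqrt{1+\sigma(t)^2/\kappa^2}}.
\]
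Replacing $\kappa$ with $1/\kappa$ turns this into $X_{1/k}(t)$. Thus the two
sides of (3) differ by a constant on $\Omega$. Letting $t\to1$ shows that the
constant is zero, and letting $t\to0$ then gives $R_k+R_{1/k}=1$. Both sides
transform according to \eqref{eq:reflect}, so they agree everywhere.

Finally, $X_k(y)\to\delta_k$ as $y\to1$ along the real axis. This proves (4) at
$1$, and the assertion at $0$ follows by differentiating (3).
\end{proof}

\begin{lemma}\label{lem:series}
For every $k>0$, we have $R(\delta_k)=R_k$. In particular, $R$ is a decreasing
homeomorphism from $(0,1/2)$ onto $(0,1)$.
\end{lemma}

\begin{proof}
We have $\delta_1=1/2-1/\pi$, and $R_1=1/2$ by
Proposition~\ref{prop:potential}(3). Now let $k<1$. Then $\delta_k=1/2-E/\pi$,
and substituting $\sin\theta=k\sin\theta'$ gives
$\delta_{1/k}=1/2-(E-k'^2K)/(\pi k)$. Because $R_{1/k}=1-R_k$, it suffices to show
that $1-R_k=S(k)$.

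We use the classical formulas $I(k)=K'$, $dE/dk=(E-K)/k$, and
$dK/dk=(E-k'^2K)/(kk'^2)$, along with Jacobi's expansion
\[
T:=\Big(\frac{2k'K}\pi\Big)^2=1-8\sum_{j\ge1}(-1)^{j-1}\frac{jq^j}{1+q^j}
\]
(see \cite{BB}). They imply that $dT/dk=-8K(K-E)/(\pi^2k)$. The derivative of $H$
at $q^j/(1+q^j)$ is $j\log_2(1/q)$, and hence
\[
\ln2\cdot\frac{dS}{dk}=-\frac{\ln(1/q)}8\,\frac{dT}{dk}
=\frac{(K-E)K'}{\pi k}=\omega(k)I(k).
\]
Both $S(k)$ and $1-R_k$ tend to $0$ as $k\to0$, so they are equal.
\end{proof}

The function $u_k$ was found by seeking the largest subharmonic function below
the two bounds in the proof of Lemma~\ref{lem:mass}. Superposing the solutions
for a nested family of contact sets, in the manner of Buyarov and Rakhmanov
\cite{BR}, leads to an Abel integral equation whose solution is $\omega$.

\section{The linear programming bound at every distance}\label{sec:lp}

This section proves Theorem~\ref{thm:main}. A radial function $f$ on
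$\{0,1\}^n$ is determined by $P(y)=\sum_xf(x)y^{|x|}$, which can be any real
polynomial of degree at most $n$. The polynomial attached to $\ft f$ is the
MacWilliams transform
\[
P^\sharp(t)=(1+t)^nP\Big(\frac{1-t}{1+t}\Big).
\]
Thus $P^{\sharp\sharp}=2^nP$, $\ft f(0)=P(1)=P^\sharp(0)$, and
$2^nf(0)=P^\sharp(1)$. The transform is multiplicative if the lengths $n$ are
added. We write $\|P\|$ for the sum of the absolute values of the coefficients.

\subsection{Optimality}

The lower bound comes from the following limit on concentration.

\begin{lemma}\label{lem:mass}
Let $k>0$ and $0<\alpha<\delta_k$. If $n$ is sufficiently large, then every
nonzero polynomial $P=\sum_{w=0}^nF_wy^w$ with $\|P^\sharp\|\le2^{nR_k}\|P\|$
satisfies
\[
\sum_{w<\alpha n}|F_w|<\frac{\|P\|}2.
\]
\end{lemma}

\begin{proof}
Normalize so that $\|P\|=1$. Then $|P|\le1$ on the unit circle. If
$P^\sharp=\sum_jG_jt^j$, then
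\begin{equation}\label{eq:inverse}
P(y)=2^{-n}\sum_{j=0}^nG_j(1-y)^j(1+y)^{n-j},
\end{equation}
and so
\[
|P(y)|\le\big(2^{R_k-1}\max(|1+y|,|1-y|)\big)^n.
\]
By Proposition~\ref{prop:potential}(1), the function $n^{-1}\ln|P|-u_k$ is
nonpositive on $A_k\cup B_k$ and subharmonic elsewhere. Its upper limit at
infinity is also nonpositive, because $u_k(y)-\ln|y|\to(R_k-1)\ln2$. The maximum
principle gives $|P|\le e^{nu_k}$ throughout $\C$.

For $0<r<1$ and $w<\alpha n$, Cauchy's estimate and
Proposition~\ref{prop:potential}(2) now yield
\[
|F_w|\le\exp\big(n(u_k(r)-\alpha\ln r)\big).
\]
Since $u_k(1)=0$ and $u_k'(1)=\delta_k>\alpha$, the exponent is negative for
$r$ close to $1$. Fixing such an $r$ shows that the sum in the lemma is
exponentially small.
\end{proof}

Suppose $f$ is radial and admissible for distance $\delta n$, and choose $k$ with
$\delta_k>\delta$. We have $F_w\le0$ for $w\ge\delta n$ while $\sum_wF_w>0$, so
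the coefficients with $w<\delta n$ account for at least half of $\|P\|$. For
large $n$, Lemma~\ref{lem:mass} therefore implies that
\[
2^nf(0)=\|P^\sharp\|>2^{nR_k}\|P\|\ge2^{nR_k}\ft f(0).
\]
Letting $\delta_k$ decrease to $\delta$, we conclude that
\begin{equation}\label{eq:lower}
\liminf_{n\to\infty}\frac1n\log_2\LP(n,\delta n)\ge R(\delta).
\end{equation}

\subsection{Doubly positive polynomials}

Call a polynomial \emph{positive} if all its coefficients, from the constant
term to the leading term, are strictly positive. A polynomial $p$ of degree
$N\ge1$ is \emph{doubly positive} if $p$ and $p^\sharp$, computed with length
$N$, are both positive of degree $N$. We will use two published results.

\begin{theorem}[De Angelis \cite{DA}; see also \cite{BE}]\label{thm:DA}
Let $p(y)=\sum_{j=0}^Nc_jy^j$ be a real polynomial with
$c_0,c_1,c_{N-1},c_N>0$, and suppose $|p(y)|<p(|y|)$ for all
$y\in\C\setminus[0,\infty)$. Then $p^m$ is positive for all large $m$.
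\end{theorem}

\begin{theorem}[Odlyzko and Richmond \cite{OR}]\label{thm:OR}
If $p$ is positive, then the coefficients of $p^m$ form a log-concave sequence
for all large $m$.
\end{theorem}

The main step in the upper bound is the next proposition. Its proof follows the
plan of \cite{BE}: clear the Riesz measure away from the real axis, discretize
it, and apply Theorem~\ref{thm:DA}. The new requirement is that each step must
respect positivity in two coordinates at once.

\begin{proposition}\label{prop:approx}
For each $k>0$, the function $u_k$ is a limit in $C^1[0,1]$ of functions
$(\deg p)^{-1}\ln p$ with $p$ doubly positive.
\end{proposition}

\begin{proof}
Identify $\C\cup\{\infty\}$ with the unit sphere by
\[
y\mapsto z=(z_1,z_2,z_3)=\frac{(1-|y|^2,\ 2\Re y,\ 2\Im y)}{1+|y|^2}.
\]
The real axis becomes the equator $z_3=0$, and the substitution
$t=(1-y)/(1+y)$ becomes $(z_1,z_2,z_3)\mapsto(z_2,z_1,-z_3)$. Let
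\[
\varphi(z)=u_k(y)-\tfrac12\ln(1+|y|^2).
\]
This function is continuous on the sphere and even in each coordinate, and
$\Delta\varphi\ge-1/2$ as a distribution, where $\Delta$ is the spherical
Laplacian. Since $|1+t|^2(1+|y|^2)=2(1+|t|^2)$,
Proposition~\ref{prop:potential}(3) shows that $\varphi$ differs by a constant
from $u_{1/k}(t)-\frac12\ln(1+|t|^2)$.

The circles $|y|=r$ and $|t|=r$ have the forms
\begin{equation}\label{eq:circles}
z(\theta)=(z_1,\varrho\cos\theta,\varrho\sin\theta)\quad\text{and}\quad
z(\theta)=(\varrho\cos\theta,z_2,-\varrho\sin\theta),
\end{equation}
respectively, where $\varrho=2r/(1+r^2)$. By
Proposition~\ref{prop:potential}(2) for $k$ and $1/k$, the value
$\varphi(z(\theta))$ is a nonincreasing function of $\sin^2\theta$ on every circle
of either family. In Steps 1 and 2, $z(\theta)$ denotes a circle of either family.

\emph{Step 1: clearing a band.} For small $a>0$, let $W_a=\{|z_3|<a\}$. Let
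$\varphi_a$ be the continuous function that equals $\varphi$ outside $W_a$ and
satisfies $\Delta\varphi_a=-1/2$ in $W_a$. As a Poisson modification of
$\varphi$, it satisfies $\Delta\varphi_a\ge-1/2$ everywhere, and it is even in each
coordinate. Moreover, $\varphi_a\to\varphi$ uniformly as $a\to0$. To see this,
approximate $\varphi$ uniformly by a smooth function and use the barrier
$a^2-z_3^2$, whose Laplacian is at most $-1$ in $W_a$.

We claim that
\begin{equation}\label{eq:max}
\varphi_a(z(\theta))\le\varphi_a(z(0)).
\end{equation}
Fix one family of circles and $0<\gamma\le\pi/4$. Let $\tau$ be the reflection
$\theta\mapsto2\gamma-\theta$ of the sphere, and let $D$ be the lune
$\gamma-\pi/2<\theta<\gamma$. The function $h=\varphi_a\circ\tau-\varphi_a$ vanishes
on $\partial D$ by evenness, and it is subharmonic in $D\cap W_a$. On $D$ we have
\[
\sin^2(2\gamma-\theta)-\sin^2\theta=\sin(2\gamma)\sin(2\gamma-2\theta)\ge0.
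\]
Hence if $z\in D\setminus W_a$, then $\tau z\notin W_a$ and
$h(z)=\varphi(\tau z)-\varphi(z)\le0$. By the maximum principle, $h\le0$ on $D$.
Evaluating at $\theta=0$ proves \eqref{eq:max} for angles $2\gamma\in(0,\pi/2]$,
and evenness gives the other angles.

\emph{Step 2: discretizing.} The Riesz representation on the sphere says that
\[
\varphi_a(z)=C+\int\ln|z-\zeta|\,d\nu(\zeta),
\]
where $\nu$ is a probability measure supported outside $W_a$ and invariant under
sign changes of the coordinates. For $N$ divisible by $8$, choose multisets
$\{\zeta_1,\dots,\zeta_N\}$ outside $W_a$, with the same invariance, whose
empirical measures converge weakly to $\nu$. Put
\[
\psi_N(z)=C+\frac1N\sum_{j=1}^N\ln|z-\zeta_j|\qquad\text{and}\qquad
e_N=\psi_N-\varphi_a.
\]
Then $e_N\to0$ in $C^2$ on $\overline{W}_{a/2}$, where the kernel is smooth. We
also have $\limsup_N\max e_N\le0$ on the whole sphere. Indeed, upper
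semicontinuity of the kernel gives $\limsup_N\psi_N(z^{(N)})\le\varphi_a(z)$
whenever $z^{(N)}\to z$, and $\varphi_a$ is continuous.

It follows that there are numbers $\varepsilon_N>0$ tending to $0$ such that
\begin{equation}\label{eq:error}
e_N(z(\theta))-e_N(z(0))\le\varepsilon_N\varrho\theta^2\qquad(|\theta|\le\pi)
\end{equation}
on all the circles \eqref{eq:circles}. If $\varrho|\theta|\le a/2$, then the arc
from $z(0)$ to $z(\theta)$ lies in $\overline{W}_{a/2}$. Along it $e_N$ is an even
function of the angle with second derivative $o(1)\varrho$, so \eqref{eq:error}
follows from Taylor's theorem. Otherwise $\varrho\theta^2\ge a^2/4$, and it suffices
that the left side is at most $o(1)$.

Let $p_N$ be the polynomial of degree $N$ with roots corresponding to the
$\zeta_j$ and with positive leading coefficient, scaled so that
\[
N^{-1}\ln|p_N(y)|=\psi_N(z)+\tfrac12\ln(1+|y|^2).
\]
The same formula holds for $p_N^\sharp(t)$, with $t$ in place of $y$, up to an
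additive constant. By the symmetry of the roots, none of which is real, $p_N$ and
$p_N^\sharp$ are even real polynomials of degree $N$ taking positive values on
$\R$. By \eqref{eq:max} and \eqref{eq:error}, each $g\in\{p_N,p_N^\sharp\}$ satisfies
\[
\ln\frac{|g(re^{i\theta})|}{g(r)}\le N\varepsilon_N\varrho\theta^2.
\]

\emph{Step 3: making the inequality strict.} The transform of $2+y$ is $3+t$.
There is an absolute constant $c>0$ such that for $b\in\{2,3\}$ and
$|\theta|\le\pi$,
\[
\ln\frac{|b+re^{i\theta}|}{b+r}\le-\frac{2br\sin^2(\theta/2)}{(b+r)^2}
\le-c\varrho\theta^2.
\]
Let $L=\lfloor N\varepsilon_N/c\rfloor+1$, so that $L=o(N)$. Then $p_N(y)(2+y)^L$ and
its transform $p_N^\sharp(t)(3+t)^L$ both satisfy the strict inequality in
Theorem~\ref{thm:DA}. Their two lowest and two highest coefficients are positive,
because $p_N$ and $p_N^\sharp$ are even. Therefore a high power of $p_N(y)(2+y)^L$
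is doubly positive.

Taking a power does not change $(\deg p)^{-1}\ln p$. Letting $N\to\infty$ and then
$a\to0$, we obtain a sequence of doubly positive $p$ for which
$(\deg p)^{-1}\ln p\to u_k$ pointwise on $(0,1)$. These functions are convex in
$\ln y$ and the limit is $C^1$, so the convergence holds in $C^1$ on compact
subsets of $(0,1)$.

\emph{Step 4: the endpoints.} For $0<\eta<1/3$, let $U=1+\eta y$ and
$V=\eta+(1-3\eta)y$. Given a doubly positive $p$ of degree $N$, set
$\tilde p=U^Np(V/U)$, which is positive. By \eqref{eq:inverse}, $\tilde p$ is a
positive linear combination of the products $(U-V)^j(U+V)^{N-j}$, and
\[
(U+V)^\sharp=(2-\eta)+3\eta t,\qquad(U-V)^\sharp=3\eta+(2-5\eta)t.
\]
Hence $\tilde p$ is doubly positive. The map $V/U$ takes $[0,1]$ into $(0,1)$, so
along the sequence from Step 3,
\[
(\deg\tilde p)^{-1}\ln\tilde p\to\ln U+u_k(V/U)\quad\text{in }C^1[0,1].
\]
As $\eta\to0$, the right side tends to $u_k$ in $C^1[0,1]$ by
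Proposition~\ref{prop:potential}(4).
\end{proof}

For a doubly positive $p$ of degree $N$, define
\[
\mu(p)=\frac{p'(1)}{Np(1)}\qquad\text{and}\qquad
\rho(p)=\frac1N\log_2\frac{p^\sharp(1)}{p^\sharp(0)}.
\]
In terms of $v=N^{-1}\ln p$, we have $\mu(p)=v'(1)$, $\mu(p^\sharp)=(1-v'(0))/2$,
and $\rho(p)=1+(v(0)-v(1))/\ln2$. Thus Proposition~\ref{prop:approx} provides doubly
positive polynomials with
\begin{equation}\label{eq:limits}
\big(\mu(p),\ \mu(p^\sharp),\ \rho(p)\big)\to\big(\delta_k,\ \delta_{1/k},\ R_k\big).
\end{equation}

\subsection{Asymptotically optimal auxiliary functions}

It remains to introduce a sign change, and one linear factor is enough.

\begin{lemma}\label{lem:tail}
Let $p$ be positive of degree $N$, and suppose $y_1>0$ satisfies
$y_1p'(y_1)<\alpha Np(y_1)$. Let $\ell$ be a fixed product, possibly empty, of
positive linear polynomials. For all large $m$, the coefficients of
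$(y-y_1)\ell(y)p(y)^m$ in degrees at least $\alpha Nm$ are nonnegative.
\end{lemma}

\begin{proof}
Write $\ell p^m=\sum_wa_wy^w$ and $b_w=a_wy_1^w$. Multiplication by a positive
linear polynomial preserves log-concavity, so Theorem~\ref{thm:OR} shows that
$(b_w)$ is log-concave, and hence unimodal, for large $m$.

After normalization, $(b_w)$ is the law of a sum of $m$ independent copies of a
bounded variable with mean less than $\alpha N$, plus one more independent
bounded variable. By Hoeffding's inequality, the range $w\ge\alpha Nm-1$ has
exponentially small probability. A mode has probability at least
$1/(Nm+\deg\ell+1)$, so it lies below this range. Thus, for $w\ge\alpha Nm$ the
coefficient $a_{w-1}-y_1a_w=y_1^{1-w}(b_{w-1}-b_w)$ is nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\varepsilon>0$. Applying \eqref{eq:limits} with $\delta_k$ slightly less than
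$\delta$, we obtain a doubly positive $p$, of degree $N$ say, with $\mu(p)<\delta$
and $\rho(p)<R(\delta)+\varepsilon$. Choose $y_1>1$ so close to $1$ that
$y_1p'(y_1)<\delta Np(y_1)$. Write $n=Nm+j+1$ with $0\le j<N$, and let
\[
P(y)=(y_1-y)p(y)^m.
\]
For large $n$, Lemma~\ref{lem:tail} shows that the coefficients of $P$ in degrees
at least $\delta n$ are nonpositive. Its transform with length $n$ is
\[
P^\sharp(t)=\big((y_1-1)+(y_1+1)t\big)(1+t)^jp^\sharp(t)^m,
\]
which is positive. The corresponding function is therefore admissible, and
\[
\LP(n,\delta n)\le\frac{P^\sharp(1)}{P^\sharp(0)}
=\frac{2^{j+1}y_1}{y_1-1}\,2^{Nm\rho(p)}.
\]
Hence $\limsup_nn^{-1}\log_2\LP(n,\delta n)\le R(\delta)+\varepsilon$. Together with
\eqref{eq:lower}, this proves the theorem.
\end{proof}

\section{The $\pm1$ uncertainty principles on the cube}\label{sec:sign}

We now prove Theorem~\ref{thm:sign}. In terms of polynomials, we seek $P\ne0$
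such that $P$ has nonnegative coefficients in degrees at least $\alpha n$,
$sP^\sharp$ has nonnegative coefficients in degrees at least $\beta n$, and
$P(1)\le0$ and $sP^\sharp(1)\le0$.

\subsection{Nonexistence}

Suppose $R(\alpha)+R(\beta)>1$. Because $R_k+R_{1/k}=1$, there is a $k$ with
$\alpha<\delta_k$ and $\beta<\delta_{1/k}$. The sign conditions place at least half
of $\|P\|$ in degrees below $\alpha n$, and at least half of $\|P^\sharp\|$ in
degrees below $\beta n$. For large $n$, Lemma~\ref{lem:mass} applied to $P$ and to
$P^\sharp$ then gives
\[
\|P^\sharp\|>2^{nR_k}\|P\|\qquad\text{and}\qquad
2^n\|P\|>2^{nR_{1/k}}\|P^\sharp\|.
\]
Multiplying these inequalities yields a contradiction.

\subsection{Existence}

Suppose $R(\alpha)+R(\beta)<1$. For $s=-1$, we adapt the passage from $f$ to
$\ft f-f$ used in \cite{CE,CG}. Let $P_1$ and $P_2$ correspond to optimal admissible
functions for distances $\alpha n$ and $\beta n$, with $P_i(1)=1$, and let
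$M_i=P_i^\sharp(1)$. Theorem~\ref{thm:main} implies that $M_1M_2<2^n$ for large $n$.
Set
\[
P=2^{-n}M_1P_2^\sharp-P_1,\qquad\text{so that}\qquad P^\sharp=M_1P_2-P_1^\sharp.
\]
The coefficients have the required signs, $P(1)=2^{-n}M_1M_2-1<0$, and
$P^\sharp(1)=0$.

For $s=1$, choose $k$ with $\delta_k<\alpha$ and $\delta_{1/k}<\beta$. By
\eqref{eq:limits}, there is a doubly positive $p$ of some degree $N$ with
$\mu(p)<\alpha$ and $\mu(p^\sharp)<\beta$. Take $y_1,t_1>1$ sufficiently close to $1$,
write $n=Nm+j+2$ with $0\le j<N$, and set
\[
P(y)=(y-y_1)\big((t_1-1)+(t_1+1)y\big)p(y)^m.
\]
Then
\[
P^\sharp(t)=2(t-t_1)\big((y_1-1)+(y_1+1)t\big)(1+t)^jp^\sharp(t)^m.
\]
Both polynomials are negative at $1$, and Lemma~\ref{lem:tail} gives the required
signs of their coefficients for large $n$. This completes the proof of
Theorem~\ref{thm:sign}.

\section{Numerical comparisons}\label{sec:numerics}

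Table~\ref{table} compares $R$ with the Gilbert--Varshamov lower bound
$1-H(\delta)$ and with the better of the two upper bounds from \cite{MRRW}. The
entries are rounded evaluations of the formulas, without certified error bounds,
and no proof depends on them.

\begin{table}[ht]
\caption{The linear programming exponent and the classical bounds.}\label{table}
\begin{tabular}{cccc}
\toprule
$\delta$ & $1-H(\delta)$ & $R(\delta)$ & \cite{MRRW}\\
\midrule
$0.1$ & $0.5310$ & $0.6925$ & $0.6927$\\
$0.2$ & $0.2781$ & $0.4587$ & $0.4614$\\
$0.3$ & $0.1187$ & $0.2481$ & $0.2502$\\
$0.4$ & $0.0290$ & $0.0813$ & $0.0815$\\
\bottomrule
\end{tabular}
\end{table}

The last two columns are close, which explains why the computations in \cite{BJ}
suggested that the bounds of 1977 might be optimal for the program. At low rates
the difference can be read off from \eqref{eq:R}. If $\delta=1/2-\varepsilon$, then
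$\varepsilon=k/4+k^3/32+O(k^5)$ and $k=4q^{1/2}(1-4q+O(q^2))$. Hence
$1/2-\sqrt{\delta(1-\delta)}=q-3q^2+O(q^3)$, and the first two terms of $S(k)$ give
\[
R(\delta)=H\Big(\frac12-\sqrt{\delta(1-\delta)}\Big)-\frac{\varepsilon^4}{\ln2}
+O\Big(\varepsilon^6\ln\frac1\varepsilon\Big)
\]
as $\varepsilon\to0$. The first term is the first bound of \cite{MRRW}, so
$\varepsilon^4/\ln2$ is asymptotically the largest improvement on it that
Delsarte's program allows.

Our argument uses the reflection symmetries \eqref{eq:reflect}, which are special
to the binary alphabet. We have not determined the corresponding exponents for
larger alphabets or for spherical codes.

\end{document}
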